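# The bottom of the spectrum of the white-noise Anderson Hamiltonian in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the renormalized operator $-\Delta+\xi$, where $\xi$ is white noise on $\mathbb R^2$ or $\mathbb R^3$, and prove three results.

1. We find the exact asymptotics of the Lifshitz tail of the integrated density of states, including the constant prefactor.
2. In a large box, the lowest eigenvalues and their localization centers converge to a Poisson process, and the eigenfunctions converge to the ground state of the cubic Schrödinger equation. This settles two conjectures of Hsu and Labbé, with a corrected centering.
3. On the whole space, Anderson and dynamical localization hold at all sufficiently negative energies.

## 1. Introduction

Let $d\in\{2,3\}$. The Anderson Hamiltonian is the limit as $\varepsilon\to0$ of $-\Delta+\xi_\varepsilon+C_\varepsilon$, where $\xi_\varepsilon$ is mollified white noise and $C_\varepsilon\to\infty$. It was constructed in finite volume in [AC, GUZ, Lab, MvZ]. The operator $H$ on $\mathbb R^d$ is the strong resolvent limit constructed in [HL2], and its spectrum is $\mathbb R$.

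Let $H_U$ be the Dirichlet operator on a bounded open set $U$. Write $\lambda_k(U)$ for its eigenvalues and $n_U(\lambda)=\#\{k:\lambda_k(U)\le\lambda\}$. Put $\Lambda_L=(-L/2,L/2)^d$. The integrated density of states $N$ is the deterministic right-continuous function such that, almost surely, $L^{-d}n_{\Lambda_L}\to N$ at every continuity point [MvZ].

Let $Q$ be the positive radial decaying solution of $-\Delta Q+Q=Q^3$. Write $\|\cdot\|$ for the $L^2$ norm, and set
$$m=\int Q^4,\qquad \sigma=\|\partial_1(Q^2)\|,\qquad \psi=Q/\|Q\|.$$

### Previous results

In dimension one, Dumaz and Labbé [DL1] proved Poisson statistics at the bottom of the spectrum and found the shape of the eigenfunctions. See [DL2] for localization on the line. The Riccati transform behind these results is not available for $d\ge2$.

For $d=2,3$, only leading orders were known.

- Chouk and van Zuijlen [CvZ] for $d=2$, and Hsu and Labbé [HL1] for $d\le3$, proved $\lambda_k(\Lambda_L)\sim-(\frac{2d}{m}\log L)^{2/(4-d)}$. Poisson fluctuations and the shape $\psi$ were conjectured in [HL1].
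- Matsuda [Mat] and Matsuda and van Zuijlen [MvZ] proved $\log N(-E)\sim-\frac m2E^{2-d/2}$. The prefactor has been studied non-rigorously by Halperin–Lax, Zittartz–Langer, Cardy and Brézin–Parisi [HaLa, ZL, Car, BP].
- Ueki [Uek] proved pure point spectrum with exponentially decaying eigenfunctions at low energy for $d=2$. I know of no such result for $d=3$.

For extreme eigenvalues of lattice models, see [BK].

### New results

Let $G$ denote both $(1-\Delta)^{-1}$ and its kernel. The operator $K=QGQ$ is Hilbert–Schmidt. Its eigenvalues (see §2.1) are
$$\kappa_0=1>\kappa_1=\dots=\kappa_d=\tfrac13>\kappa_{d+1}\ge\dots>0.$$
Define
$$\mathcal C_d=\frac{\sigma^d\,e^{-1-d/3}}{(2\pi)^{(d+1)/2}\sqrt m}\ \prod_{j>d}\Big(\frac{1-\kappa_j}{1-3\kappa_j}\Big)^{1/2}e^{-\kappa_j}.$$
The product converges because $\sum\kappa_j^2<\infty$.

The operator is defined up to an additive constant. For $d=2$ we fix it by taking $C_\varepsilon=\mathbb E[\xi_\varepsilon\, G\xi_\varepsilon]$. For $d=3$ the results do not depend on the choice.

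**Theorem 1 (exact Lifshitz tail).** As $E\to\infty$, $N(-E)/N_0(E)\to1$, where
$$N_0(E)=\begin{cases}\mathcal C_2\,E^{\frac32-\frac m{8\pi}}\,e^{-mE/2},&d=2,\\[2pt] \mathcal C_3\,e^{-\frac m{16\pi}}\,E^2\,e^{-m\sqrt E/2},&d=3.\end{cases}$$

Let $a_L$ be the large solution of $L^dN_0(a_L)=1$, and let $b_L=a_L^{d/2-1}/\|Q\|^2$. Let $(\lambda_k,\varphi_k)$ be the normalized eigenpairs of $H_{\Lambda_L}$, and let $U_k$ be a maximum point of $|\varphi_k|$.

**Theorem 2 (Poisson statistics and shape).** As $L\to\infty$:

(a) The sequence $\big((\lambda_k+a_L)/b_L,\ U_k/L\big)_{k\ge1}$ converges in law to the points, ordered by first coordinate, of a Poisson process on $\mathbb R\times[-\frac12,\frac12]^d$ with intensity $e^x\,dx\,du$.

(b) For each $k$, in probability,
$$a_L^{-d/4}|\varphi_k|\big(U_k+\cdot/\sqrt{a_L}\big)\to\psi\ \text{ in }L^2\cap L^\infty(\mathbb R^d),\qquad a_L^{-1}\xi\big(U_k+\cdot/\sqrt{a_L}\big)\to-Q^2\ \text{ in }H^{-2}_{\rm loc}.$$

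These are the two conjectures of [HL1], except for the centering. The centering $\tilde a_L$ proposed there corresponds to the prefactor $E^{d/2}$. If $p_d$ is the power of $E$ in $N_0$, then $(a_L-\tilde a_L)/b_L\sim(p_d-d/2)\log a_L$. Since $p_2\approx0.569$ and $p_3=2$, the correction is necessary.

Let $1_x$ be the indicator of the unit cube centered at $x\in\mathbb Z^d$.

**Theorem 3 (localization).** There is $E_0$ such that, almost surely, the spectrum of $H$ in $(-\infty,-E_0)$ is pure point, with exponentially decaying eigenfunctions. Moreover, with $P=1_{(-\infty,-E_0)}(H)$, for every $n$,
$$\mathbb E\sup_{|g|\le1}\|1_x\,g(H)P\,1_y\|\le C_n(1+|x-y|)^{-n}.$$

As a check on the constant, the analogous formula in $d=1$, where there is no renormalization, has no factors $e^{-\kappa_j}$ or $e^{-1-d/3}$. There $m=\frac{16}3$, $\sigma^2=\frac{64}{15}$, $\kappa_j=\frac2{(j+1)(j+2)}$ and $\prod_{j>1}\frac{1-\kappa_j}{1-3\kappa_j}=5$. This gives $\pi^{-1}\sqrt E\,e^{-\frac83E^{3/2}}$, the known value [DL1].

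### Method

At the length scale $E^{-1/2}$ the noise is weak. Gaussian isoperimetry then reduces rare events to deterministic $L^2$ perturbations of an almost free operator. Following the idea of Halperin and Lax, we locate the deep wells as critical points of a filtered noise, and we count them by the Kac–Rice formula.

The count requires a second-order expansion of a renormalized eigenvalue. We obtain it by making the coupling constant complex, so that Cauchy's estimate bounds the remainder uniformly in $\varepsilon$. For Laplace asymptotics of singular SPDEs at an isolated minimizer, compare [FK]. The only stochastic estimates from singular SPDE theory that we use are those quoted in Proposition 2.1.

## 2. Preliminaries

Functions are real unless stated otherwise, and $Q_y=Q(\cdot-y)$, with the same notation for other translates. Since $G\in L^2$,
$$\|\phi_1G\phi_2\|_{HS}\le C\|\phi_1\|_4\|\phi_2\|_4.\tag{2.1}$$

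### 2.1 The ground state

We use the following classical facts [Kwo, Wei, Lio].

**(Q1)** $Q$ is smooth and strictly radially decreasing, and all its derivatives decay exponentially. Also $\|Q\|_{H^1}^2=m$ and $\|Q\|^2=(1-d/4)m$.

**(Q2)** We have $\sqrt m\,\|v\|_4^2\le\|v\|_{H^1}^2$. If $\|v_n\|_4^4=m$ and $\|v_n\|_{H^1}^2\to m$, then the $H^1$ distance from $v_n$ to $\{\pm Q_y:y\in\mathbb R^d\}$ tends to $0$.

**(Q3)** The operator $-\Delta+1-3Q^2$ has exactly one negative eigenvalue, and its kernel is spanned by the $\partial_iQ$.

We have $KQ^2=Q^2$ and $K\partial_i(Q^2)=\frac13\partial_i(Q^2)$. By (Q3) and the Birman–Schwinger principle, the other eigenvalues of $K$ are below $\frac13$.

### 2.2 The exponential transform

Fix a radial mollifier $\varrho$ with $\hat\varrho\in C_c^\infty$, and put $g_\varepsilon=\int G\,(\varrho_\varepsilon*\varrho_\varepsilon)$. Expanding $G$ at $0$ gives
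$$g_\varepsilon=\tfrac1{2\pi}\log\tfrac1\varepsilon+\text{const}+o(1)\quad(d=2),\qquad g_\varepsilon=\tfrac{\text{const}}\varepsilon-\tfrac1{4\pi}+o(1)\quad(d=3).\tag{2.2}$$

A *triple* $(w,F,f)$ consists of two functions $w,f$ and a vector field $F$. It *represents* $V$ if
$$V=\Delta w+\nabla w\cdot\nabla w+e^{-2w}(f-\operatorname{div}F).$$
This device comes from [HaiL, GUZ, MvZ]. We need it with a complex coupling.

**Proposition 2.1.** Let $\xi$ be white noise on the unit torus. There are constants $c_\varepsilon$, continuous in $\varepsilon$ and zero if $d=2$, such that $z\xi_\varepsilon+z^2g_\varepsilon+z^4c_\varepsilon$ is represented by a smooth triple with the following properties. It is entire in $z$, real for real $z$, and zero at $z=0$. It converges in probability as $\varepsilon\to0$, uniformly in space and locally uniformly in $z$.

*Proof.* Write $\mathscr C^\alpha$ for the Hölder–Besov spaces, and $\prec,\circ$ for the paraproduct and the resonant product. With $G=(1-\Delta)^{-1}$ on the torus, set
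$$X_1=-G\xi_\varepsilon,\qquad X_2=G(|\nabla X_1|^2-c'_\varepsilon),\qquad X_3=2G(\nabla X_1\cdot\nabla X_2),$$
$$X_4=G(2\nabla X_1\cdot\nabla X_3+|\nabla X_2|^2-c_\varepsilon).$$
Here $c'_\varepsilon$ and, for $d=3$, $c_\varepsilon$ are the centering constants. By Poisson summation, $g_\varepsilon-c'_\varepsilon$ converges. Fix $\alpha\in(\frac13,\frac12)$. We quote the following convergences in probability.

- For $d=2$, $(X_1,|\nabla X_1|^2-c'_\varepsilon)$ converges in $\mathscr C^{2\alpha}\times\mathscr C^{2\alpha-1}$ [HaiL; MO, §1].
- For $d=3$, $(X_1,X_2,X_3,X_4,\nabla X_1\circ\nabla X_4)$ converges in $\mathscr C^\alpha\times\mathscr C^{2\alpha}\times\mathscr C^{1+\alpha}\times\mathscr C^{1+\alpha}\times\mathscr C^{2\alpha-1}$ [CC; GUZ, §2]. See also [DJZ, §2.1].

Take $w=zX_1$ if $d=2$, and $w=\sum_{j\le4}z^jX_j$ if $d=3$. Let $Z$ be the potential minus $\Delta w+\nabla w\cdot\nabla w$. We claim that $e^{2w}Z$ converges in $\mathscr C^{\alpha-1}$. Then $f=G(e^{2w}Z)$ and $F=\nabla f$ have the required properties.

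For $d=2$, $Z=z^2(g_\varepsilon-|\nabla X_1|^2)-w$, and the claim is the usual product estimate. For $d=3$,
$$Z=z^2(g_\varepsilon-c'_\varepsilon)-w-\sum_{i+j\ge5}z^{i+j}\nabla X_i\cdot\nabla X_j.$$
This equals $-2z^5\,\nabla X_4\prec\nabla X_1$ plus terms that converge in $\mathscr C^{2\alpha-1}$. Also $e^{2(w-zX_1)}$ converges in $\mathscr C^{2\alpha}$. Since $3\alpha>1$, only $e^{2zX_1}\circ(\nabla X_4\prec\nabla X_1)$ needs attention. The commutator and paralinearization lemmas of [GIP, §2] express it continuously in terms of $X_1$, $X_4$ and $X_1\circ\nabla X_1$. Finally, $X_1\circ\nabla X_1=\frac12\nabla(X_1\circ X_1)$ converges in $\mathscr C^{2\alpha-1}$. ∎

Let $\zeta$ be white noise on $\mathbb R^d$. Periodize its restriction to $\Lambda_S$, and apply the proposition after rescaling, with $z=\tau S^{2-d/2}$. On compact subsets of $\Lambda_S$, the potential
$$\tau\zeta_\varepsilon+\tau^2S^{2-d}g_{\varepsilon/S}+\tau^4c_{\varepsilon/S}\tag{2.3}$$
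is then represented by $(w,S^{-1}F,S^{-2}f)(\cdot/S)$. The periodization causes an error that tends to zero uniformly, and we absorb it into $f$.

### 2.3 Quadratic forms

Suppose that real smooth triples represent $V_k$ near $\bar U$ and converge to $(w,F,f)$, the first two entries uniformly and the last in $L^2$. Define
$$\mathfrak a(e^wv)=\int e^{2w}|\nabla v|^2+F\cdot\nabla(v^2)+fv^2\qquad\text{on }\mathcal D(U)=e^wH_0^1(U).\tag{2.4}$$
By integration by parts, the same formula for the $k$-th triple is the form of $-\Delta+V_k$. The last two terms are infinitesimally bounded with respect to $\|v\|_{H^1}^2$. After a large constant is added to the potential, the forms in $v$ are therefore uniformly coercive and converge in norm. Hence the Dirichlet operators converge in norm resolvent sense, with their eigenvalues, to the operator of (2.4). In particular, this form depends only on the sequence $V_k$.

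Apply this to (2.3) with $\tau=1$ and two values of $S$. The lowest eigenvalue on a small ball converges in both cases, so $c_{\varepsilon/S}-c_\varepsilon$ has a limit. The limit is measurable and additive in $\log S$, so
$$c_{\varepsilon/S}-c_\varepsilon\to c_*\log S\tag{2.5}$$
for some constant $c_*$.

We take $C_\varepsilon=g_\varepsilon+c_\varepsilon$. The resulting $H_U$ is the usual operator, since up to the additive constant the limit does not depend on the mollifier [MvZ].

Choose a sequence $\varepsilon_k\to0$ along which, almost surely, $\xi_{\varepsilon_k}+C_{\varepsilon_k}$ has convergent representations on every bounded set. Call any tempered distribution with this property *admissible*. Admissibility is preserved by translations. It is also preserved by adding $h\in L^2$, which adds $\int hu^2$ to $\mathfrak a(u)$. The operator $H_U$ depends only on the noise in an arbitrary neighborhood of $\bar U$.

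For bounded Lipschitz $\chi$, (2.4) gives
$$\mathfrak a(\chi u)=\mathfrak a(u,\chi^2u)+\|u\nabla\chi\|^2.\tag{2.6}$$
If $\sum\chi_j^2=1$, $\sum|\nabla\chi_j|^2\le\theta$ and $\operatorname{supp}\chi_j\subset O_j$, then (2.6) and the min–max principle give
$$n_U(\lambda)\le\sum_jn_{U\cap O_j}(\lambda+\theta).\tag{2.7}$$
Also $n_U\ge\sum_j n_{O_j}$ whenever the $O_j$ are disjoint open subsets of $U$.

### 2.4 Rescaling

Let $E$ be large, and put
$$\beta=E^{d/4-1},\qquad R=(\log E)^2,\qquad S=50R,\qquad\gamma=\beta S^{2-d/2}.$$
The rescaled noise $\omega=E^{-1}\xi(\cdot/\sqrt E)$ equals $\beta\zeta$, with $\zeta$ a white noise.

**Until the end of Section 5, forms, eigenvalues and counting functions refer to the rescaled operator**, which on $U$ is unitarily equivalent to $E^{-1}H_{U/\sqrt E}$. By (2.2), it is the limit of $-\Delta+V_\varepsilon(1)$, where
$$V_\varepsilon(\tau)=\tau\beta\zeta_\varepsilon+\tau^2\beta^2(g_\varepsilon+\nu)+\tau^4\beta^4\tilde c_\varepsilon.$$
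For $d=2$, $\nu=\frac1{4\pi}\log E$ and $\tilde c_\varepsilon=0$. For $d=3$, $\nu=\frac1{4\pi}$ and $\tilde c_\varepsilon=c_{\varepsilon/\sqrt E}-\frac1{4\pi}$.

**Lemma 2.2.** On $B(0,20R)$, $V_\varepsilon(\tau)$ is represented by triples with the properties listed in Proposition 2.1. Their limit satisfies
$$\|w\|_\infty+\|F\|_\infty+\|f\|_\infty\le M\gamma|\tau|\qquad(|\tau|\le1/\gamma),$$
where $M\ge1$ is a finite random variable whose law does not depend on $E$.

*Proof.* Use (2.3) with $\tau\beta$ in place of $\tau$, so that $z=\gamma\tau$, and apply the Schwarz lemma on $|z|\le1$. By (2.2) and (2.5), the constants in (2.3) and in $V_\varepsilon(\tau)$ differ in the limit by $O(|\tau\beta|^2\log E)=O(\gamma|\tau|)$. Add $e^{2w}$ times this difference to $f$. ∎

Call an admissible $\omega$ *calm at $x$* if:

- the form on all open subsets of $B(x,20R)$ is given by (2.4) for a single continuous triple with $\|w\|_\infty+\|F\|_\infty+\|f\|_\infty\le\beta^{1/2}$;
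- $\|\omega\|_{H^{-2}(B(x,20R))}\le\beta^{1/2}$.

By Lemma 2.2 and the bound $\mathbb E\|\zeta\|^2_{H^{-2}(B)}\le C|B|$, the noise is calm at $x$ with probability tending to one.

Borell's inequality [Bor] implies that, if $\mathbb P(\zeta\in\mathcal A)\ge\frac12$, then
$$\mathbb P\big(\zeta\in\mathcal A+\{g:\|g\|\le r\}\big)\ge1-e^{-r^2/2}.\tag{2.8}$$
We may always take $\mathcal A$ compact, which avoids questions of measurability. Thus, for large $E$ and all $r>0$, outside an event of probability at most $e^{-r^2/(2\beta^2)}$,
$$\omega=\omega'+h,\qquad\omega'\text{ calm at }x,\qquad\|h\|\le r.\tag{2.9}$$

Assume (2.9). Let $U\subset B(x,20R)$ and $u=e^wv\in\mathcal D(U)$. Then
$$\Big|\mathfrak a(u)-\lambda\|u\|^2-\int\big(|\nabla v|^2+(h-\lambda)v^2\big)\Big|\le C\beta^{1/2}(1+|\lambda|+\|h\|)\|v\|_{H^1}^2.\tag{2.10}$$
We also have
$$\mathfrak a(u)-\lambda\|u\|^2\ge\tfrac12\|v\|^2_{H^1}-2\int\big(|h|+(\lambda+1)_+\big)v^2.$$
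Combine this with the Birman–Schwinger principle and (2.1), and separately with $\|v\|_4^2\le C\|v\|_{H^1}^{3/2}\|v\|^{1/2}$. We get
$$n_U(\lambda)\le C\big(\|h\|^2+R^d(\lambda+1)_+^2\big),\qquad\lambda_1(U)\ge-C(1+\|h\|^4).\tag{2.11}$$

## 3. Wells

Let $q=\chi(\cdot/R)Q^2$, where $\chi$ is smooth and radial, equals $1$ on $B(0,1)$, and is supported in $B(0,2)$. Then $q-Q^2=O(e^{-cR})$ in every $H^k$. Define
$$Y(z)=-\langle\omega,q_z\rangle/\|q\|^2,\qquad\Psi=Q^2*Q^2/m.$$
The function $\Psi$ tends to $0$ at infinity. It has a unique maximum $\Psi(0)=1$, with Hessian $-(\sigma^2/m)\,\mathrm{Id}$.

Fix $r_0\in(0,1)$ such that $\nabla^2\Psi\le-\sigma^2/(2m)$ on $B(0,r_0)$. Fix $\delta_0\in(0,\frac1{10})$ such that
$$\delta_0<\frac{\sigma^2}{4m},\qquad9\delta_0<1-\sup_{|y|\ge r_0}\Psi(y),\qquad2m\delta_0\le c_1.$$
Here $c_1$ is the constant of Lemma 4.2, which depends only on $d$.

A point $z$ is a **well** if $\nabla Y(z)=0$ and $\|Y(z+\cdot)-\Psi\|_{C^2(B(0,r_0))}\le\delta_0$. Its **level** is $\mu_z=\lambda_1(B(z,R))$. Both notions depend only on the noise in $B(z,2R+2)$. By strict concavity, distinct wells are at least $r_0$ apart.

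Call $\omega$ *$\delta$-tame at $x$* if (2.9) holds with $r^2=m(1+\delta)$. This fails with probability at most
$$e^{-m(1+\delta)/(2\beta^2)}.\tag{3.1}$$

**Lemma 3.1.** Let $\eta\in(0,\frac12]$. If $\delta\in(0,\delta_0)$ is small enough, $E$ is large, and $\omega=\omega'+h$ is $\delta$-tame at $x$, then:

(i) $B(x,12R)$ contains at most one well.

(ii) Let $U\subset B(x,10R)$ and $u\in\mathcal D(U)$, with $\|u\|=1$ and $\mathfrak a(u)\le-1+\delta$. Then there is a well $z$ with $\operatorname{dist}(z,U)\le2$, $\min_\pm\|u\pm\psi_z\|\le\eta$ and $\|h+Q_z^2\|\le\eta$.

(iii) $\lambda_2(B(x,10R))>-1+\delta$.

*Proof.* The contribution of $\omega'$ to $Y$ is $O(\beta^{1/2})$ in $C^2(B(x,15R))$.

(i) At a well, $Y(z)\ge1-\delta_0$. Hence
$$\|h+q_z\|^2\le m(1+\delta)-2m(1-\delta_0)+m+o(1)\le4m\delta_0.$$
Two wells $z,z'$ therefore satisfy $2m(1-\Psi(z-z'))\le16m\delta_0+o(1)$. So $|z-z'|<r_0$, and $z=z'$.

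(ii) Let $v$ be the positive multiple of $e^{-w}u$ with $\|v\|_4^4=m$. By (Q2) and (2.10),
$$(1-2\delta)m\le(1-2\delta)\|v\|_{H^1}^2\le-\int hv^2\le m\sqrt{1+\delta}.$$
It follows that $\|h+v^2\|^2\le5m\delta$. By (Q2), there is $y$ such that $v$ is close to $\pm Q_y$ in $H^1$ and $h$ is close to $-Q_y^2$ in $L^2$, with errors that tend to zero with $\delta$.

Since $v$ vanishes outside $U$, we have $\operatorname{dist}(y,U)\le1$. Moreover $Y$ is close to $\Psi(\cdot-y)$ in $C^2(B(y,3))$. So $Y$ has a local maximum $z$ close to $y$. For small $\delta$, this point is a well with the stated properties.

(iii) Otherwise (ii) applies to every point of the unit circle of a two-dimensional space, with the same well $z$. The circle is connected and symmetric, while the closed $\eta$-balls around $\psi_z$ and $-\psi_z$ are disjoint. This is a contradiction. ∎

From now on, $\delta$ is a fixed value that works for $\eta=\frac12$.

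## 4. The intensity of deep wells

Fix $s\in\mathbb R$. Let $D=B(0,R)$ and $\vartheta=(\nu-s)\|Q\|^2$, so that $\vartheta=O(\log E)$. For admissible $\omega$, put
$$T(\omega)=\min_{0\ne u\in\mathcal D(D)}\frac{\mathfrak a(u)+(1-s\beta^2)\|u\|^2}{\int Q^2u^2}.$$
Since $q=Q^2$ on $D$, the potential $\omega-tq$ satisfies
$$\lambda_1(D)\le-1+s\beta^2\quad\Longleftrightarrow\quad t\ge T(\omega).\tag{4.1}$$

### 4.1 Expansion of $T$

Let $(e_j)$ be an orthonormal eigenbasis of $K$, and let $\zeta_j=\langle\zeta,e_j\rangle$. Define $Ae_j=\alpha_je_j$, where $\alpha_0=0$ and $\alpha_j=\kappa_j/(1-\kappa_j)$ for $j\ge1$. Then $A$ is Hilbert–Schmidt, $A-K$ is trace class, and $\alpha_j\le\alpha_{d+1}<\frac12$ for $j>d$. Put
$$\Phi(\zeta)=\sum_{j\ge0}(\alpha_j\zeta_j^2-\kappa_j)=\sum_j\alpha_j(\zeta_j^2-1)+\operatorname{Tr}(A-K).$$
Almost surely $A\zeta\in L^2$, and $\Phi(\zeta+k)=\Phi(\zeta)+2\langle A\zeta,k\rangle+\langle k,Ak\rangle$ for all $k\in L^2$.

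Below, $o_{\mathbb P}(1)$ denotes random variables that do not depend on $k$ and tend to $0$ in probability as $E\to\infty$.

**Proposition 4.1.** There are $c_0,C>0$, depending only on $d$, such that with probability tending to one the following holds for all $k\in L^2$ with $\beta\|k\|\le c_0$:
$$\Big|\frac m{\beta^2}\big(T(\beta(\zeta+k))-1\big)-\frac{\langle\zeta+k,q\rangle}\beta-\vartheta+\Phi(\zeta+k)\Big|\le o_{\mathbb P}(1)(1+\|k\|^2)+C\beta\|k\|^3.$$

*Proof.* **Step 1: the problem without noise.** Let $G_D$ be the Dirichlet Green function of $1-\Delta$ on $D$. Let $T_0<T_1\le\cdots$ be the eigenvalues of $(1-\Delta)u=TQ^2u$ in $H_0^1(D)$. They are the reciprocals of the nonzero eigenvalues of $K_R=QG_DQ\le K$. Hence $T_0\ge1$ and $T_1\ge3$. A truncation of $Q$ as test function gives $T_0\le1+e^{-cR}$.

Choose eigenfunctions $u_j$, $j\ge1$, orthonormal in $L^2(Q^2dx)$, and take $u_0>0$ with $\int Q^2u_0^2=m$. The nonnegative form $\|v\|_{H^1}^2-\int Q^2v^2$ vanishes on $Q$. On the $H^1$-orthogonal complement of $Q$ it is at least $\frac23\|v\|_{H^1}^2$. Therefore
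$$\|u_0-Q\|_{H^1}\le e^{-cR}.\tag{4.2}$$

**Step 2: analyticity.** We let $\varepsilon\to0$ along a subsequence on which the triples of Lemma 2.2, and the random variables of Step 4, converge almost surely. The subsequence does not depend on $k$.

For real $\tau$, let $T_\varepsilon(\tau)$ be the minimum over $H^1_0(D)$ of
$$\int\Big(|\nabla u|^2+\big(1+V_\varepsilon(\tau)+\tau\beta k-\tau^2\beta^2s\big)u^2\Big)\Big/\int Q^2u^2.\tag{4.3}$$
Then $T_\varepsilon(1)\to T(\beta(\zeta+k))$.

Substitute $u=e^wv$, with $w=w_\varepsilon(\tau)$ from Lemma 2.2. The numerator and the denominator become the forms of bounded operators $\mathsf A_\tau$ and $\mathsf K_\tau$ on $H_0^1(D)$. These extend holomorphically to complex $\tau$. Put $\eta=M\gamma+\beta\|k\|$. For small $\varepsilon$ and $|\tau|\le1/\eta$,
$$\|\mathsf A_\tau-\mathrm{Id}\|+\|\mathsf K_\tau-\mathsf K_0\|\le C\eta|\tau|.$$

The self-adjoint operator $\mathsf K_0$ has the simple eigenvalue $1/T_0$, and the rest of its spectrum lies in $[0,\frac13]$. Thus, for $|\tau|\le c/\eta$, the operator $\mathsf A_\tau^{-1}\mathsf K_\tau$ has a simple isolated eigenvalue near $1$. Its reciprocal is a holomorphic extension of $T_\varepsilon$, bounded by $2$.

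If $\eta\le c/2$, Cauchy's estimate shows that $T_\varepsilon(1)$ differs from its second-order Taylor polynomial by at most $C\eta^3$. Since $\gamma^3/\beta^2\to0$,
$$\eta^3/\beta^2\le o_{\mathbb P}(1)+C\beta\|k\|^3.$$

**Step 3: the Taylor coefficients.** We compute them from (4.3) by ordinary second-order perturbation theory. At $\tau=1$, the Taylor polynomial of $mT_\varepsilon$ equals
$$mT_0+\beta\langle\zeta_\varepsilon+k,u_0^2\rangle+\beta^2\Big[(g_\varepsilon+\nu-s)\|u_0\|^2-\langle\zeta_\varepsilon+k,A_R(\zeta_\varepsilon+k)\rangle\Big],\tag{4.4}$$
where
$$A_R=\sum_{j\ge1}\frac{(u_0u_j)\otimes(u_0u_j)}{T_j-T_0}=u_0G_Du_0+(u_0G_DQ)\,\phi_R(K_R)\,(QG_Du_0).$$
Here $\phi_R(\kappa)=T_0/(1-T_0\kappa)$ near $[0,\frac13]$, and $\phi_R=-T_0$ near $1$. The second equality follows by expanding $G_D$ in the $u_j$.

The kernels $G_D$ increase to $G$. By (2.1), (4.2) and dominated convergence, $u_0G_Du_0$, $u_0G_DQ$ and $K_R$ all tend to $K$ in Hilbert–Schmidt norm. Hence the second summand of $A_R$ tends to $A-K$ in trace norm, and $A_R\to A$ in Hilbert–Schmidt norm.

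**Step 4: the limits.** First let $\varepsilon\to0$, and then $E\to\infty$. The centered part of $\langle\zeta_\varepsilon,A_R\zeta_\varepsilon\rangle$ tends to $\sum\alpha_j(\zeta_j^2-1)$, and $A_R\zeta_\varepsilon$ tends to $A\zeta$, both in mean square. The second summand of $A_R$ contributes $\operatorname{Tr}(A-K)+o(1)$ to the expectation. The first summand contributes
$$\iint u_0(x)u_0(y)\,G_D(x,y)\,(\varrho_\varepsilon*\varrho_\varepsilon)(x-y)\,dx\,dy.$$

If $G_D$ is replaced by $G$, this integral equals $g_\varepsilon\|u_0\|^2+o(1)$, because $\langle u_0,u_0(\cdot+y)\rangle=\|u_0\|^2+O(|y|^2)$. This cancels the divergent term in (4.4).

To bound the error of this replacement, let $r(x)=\operatorname{dist}(x,\partial D)$. The maximum principle gives
$$0\le G(x-y)-G_D(x,y)\le\min\{G(r(x)),G(r(y))\}\le\frac C{r(x)r(y)}.$$
So the error is at most $C\|u_0/r\|^2$. For fixed $\phi\in C_c^\infty$, Hardy's inequality gives $\|u_0/r\|\le2\|u_0-\phi\|_{H^1}+\|\phi/r\|$. Taking $\phi$ close to $Q$ shows that $\|u_0/r\|\to0$.

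The bracket in (4.4) is therefore $\vartheta-\Phi(\zeta+k)$, up to an error $o_{\mathbb P}(1)(1+\|k\|^2)$. Finally, $e^{-cR}$ is smaller than every power of $\beta$, so we may replace $T_0$ by $1$ and $u_0^2$ by $q$. ∎

### 4.2 Exponential integrability

Let $\Pi$ be the orthogonal projection onto the span of the mutually orthogonal functions $q,\partial_1q,\dots,\partial_dq$. As $E\to\infty$, it converges to the projection onto $\operatorname{span}(e_0,\dots,e_d)$. Put
$$\zeta^\perp=\zeta-\Pi\zeta,\qquad\Theta(\zeta)=\vartheta-\frac m{\beta^2}\big(T(\beta\zeta^\perp)-1\big).$$

**Lemma 4.2.** As $E\to\infty$, $\Theta$ converges in law to
$$\Xi=-1-\frac d3+\sum_{j>d}(\alpha_j\zeta_j^2-\kappa_j).$$
There are $c,c_1>0$, depending only on $d$, such that for large $E$,
$$\mathbb P(\Theta\ge y)\le Ce^{-(1+c)y}\qquad(0\le y\le c_1/\beta^2).$$

*Proof.* The convergence follows from Proposition 4.1 with $k=-\Pi\zeta$.

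For the tail, choose a set $\mathcal A$ of probability at least $\frac12$ on which Proposition 4.1 holds with a deterministic $o(1)$, and on which $|\Phi(\zeta)|+\|A\zeta\|+\|\Pi\zeta\|\le C$. Let $\zeta\in\mathcal A$ and $\|g\|\le r$. Then $(\zeta+g)^\perp=\zeta+k$, where $k=(1-\Pi)g-\Pi\zeta$. We have
$$\|k\|\le r+C,\qquad\langle k,Ak\rangle^{1/2}\le(\alpha_{d+1}+o(1))^{1/2}r+C.$$
Fix $\alpha'\in(\alpha_{d+1},\frac12)$. Since $\langle\zeta+k,q\rangle=0$, Proposition 4.1 gives $\Theta(\zeta+g)\le C'+\alpha'r^2$ whenever $r\le c'/\beta$, with $c'$ depending only on $d$. By (2.8), $\mathbb P(\Theta>C'+\alpha'r^2)\le e^{-r^2/2}$ in this range. As $2\alpha'<1$, the claim follows. ∎

### 4.3 Counting wells

Let $I(s)$ be the expected number, per unit volume, of wells with $\mu_z\le-1+s\beta^2$.

**Proposition 4.3.** As $E\to\infty$,
$$I(s)\sim\mathcal C_d\,\beta^{1-d}e^{-\vartheta}e^{-m/(2\beta^2)}=E^{-d/2}N_0(E)\,e^{s\|Q\|^2}.$$
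For large $E$, the intensity of all wells is at most $e^{-3m/(8\beta^2)}$.

*Proof.* The field $\nabla Y$ is smooth, stationary, Gaussian and nondegenerate. The weighted Kac–Rice formula [AW, Theorem 6.4] reads
$$\mathbb E\sum_{z\in[0,1)^d:\ \nabla Y(z)=0}\mathcal F(\omega(z+\cdot))=p_0\,\mathbb E\big[|\det\nabla^2Y(0)|\,\mathcal F(\omega)\ \big|\ \nabla Y(0)=0\big].$$
Here $p_0\sim\big(m/(\sqrt{2\pi}\,\beta\sigma)\big)^d$ is the density of $\nabla Y(0)$ at $0$. The formula holds for bounded continuous cylinder functions $\mathcal F$. Both sides define finite measures, so it extends to bounded Borel $\mathcal F$.

Under the conditioning, $\omega=\beta\zeta^\perp-tq$. Here $t=Y(0)$ is a centered Gaussian variable of variance $\beta^2/\|q\|^2$, independent of $\zeta^\perp$. Let
$$J(t,\zeta^\perp)=|\det\nabla^2Y(0)|\,1_{\{0\text{ is a well}\}}.$$
This function is bounded, and it vanishes unless $|t-1|\le\delta_0$. Since $(1-\delta_0)^2>\frac34$, the last assertion follows.

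By (4.1), $I(s)=p_0\,\mathbb E[J\,1_{\{t\ge T(\beta\zeta^\perp)\}}]$. Substituting $t=1+\beta^2(y+\vartheta)/m$ gives
$$I(s)\sim p_0\frac{\beta}{\sqrt{2\pi m}}\,e^{-\frac m{2\beta^2}-\vartheta}\int_{\mathbb R}e^{-y-\beta^2(y+\vartheta)^2/(2m)}\ \mathbb E\big[J\,1_{\{\Theta\ge-y\}}\big]\,dy.$$
The integrand vanishes for $|y|>2m\delta_0/\beta^2$. By Lemma 4.2 and the choice of $\delta_0$, it is bounded by $Ce^{-c|y|}$. For fixed $y$ we have $t\to1$, so $J\to(\sigma^2/m)^d$ in probability. By dominated convergence, the integral tends to
$$\Big(\frac{\sigma^2}m\Big)^d\,\mathbb Ee^\Xi=\Big(\frac{\sigma^2}m\Big)^de^{-1-d/3}\prod_{j>d}(1-2\alpha_j)^{-1/2}e^{-\kappa_j}.$$
Since $1-2\alpha_j=(1-3\kappa_j)/(1-\kappa_j)$, this gives the constant $\mathcal C_d$. The second expression for $I(s)$ follows from (Q1) and the values of $\beta$ and $\nu$. ∎

## 5. Proofs of Theorems 1 and 2

Let $E\to\infty$, and let $\Lambda$ be a centered cube of side $\ell$ with $|\Lambda|\,I(0)\to1$. Thus $|\Lambda|=e^{(m/2+o(1))/\beta^2}$.

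Let $\mathcal G$ be the event that $\omega$ is $\delta$-tame at every lattice point within distance $20R$ of $\Lambda$, and that no well lies within distance $2R$ of $\partial\Lambda$. This boundary layer has volume at most $e^{(m/3+o(1))/\beta^2}$. By (3.1) and Proposition 4.3,
$$\mathbb P(\mathcal G^c)\le e^{-c/\beta^2}.\tag{5.1}$$
Let $\mathcal N(\lambda)$ be the number of wells $z\in\Lambda$ with $\mu_z\le\lambda$.

### 5.1 Eigenvalues and levels of wells

**Lemma 5.1.** On $\mathcal G$, for all $\lambda\le-1+\delta/4$,
$$\mathcal N(\lambda)\le n_\Lambda(\lambda)\le\mathcal N(\lambda+e^{-cR}).$$

*Proof.* By Lemma 3.1, the balls $B(z,R)$ around the wells in $\Lambda$ are disjoint subsets of $\Lambda$. Each has at most one eigenvalue below $-1+\delta$. This gives the first inequality.

Let $\mathsf d$ be the distance to the set of wells in $\Lambda$, and let $\Omega=\Lambda\cap\{\mathsf d>3\}$. By Lemma 3.1(ii), $\lambda_1(\Omega\cap B(x,10R))>-1+\delta$ for every lattice point $x$. By (2.7), $\lambda_1(\Omega)\ge-1+\delta-C/R^2$. Hence $\mathfrak b=\mathfrak a-\lambda$ satisfies $\mathfrak b(u)\ge\frac\delta4\|u\|^2$ on $\mathcal D(\Omega)$.

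Let $u$ belong to the spectral subspace of $\Lambda$ for $(-\infty,\lambda]$. Let $\tilde u$ minimize $\mathfrak b$ on $u+\mathcal D(\Omega)$. Then $\mathfrak b(\tilde u)\le0$, and $\mathfrak b(\tilde u,\phi)=0$ for all $\phi\in\mathcal D(\Omega)$. The map $u\mapsto\tilde u$ is linear. It is injective because $\mathfrak b$ is positive on $\mathcal D(\Omega)$.

Put $\theta=\min\{1,(\mathsf d-4)_+\}\,e^{a\min(\mathsf d,R)}$, with $a^2=\delta/8$. By (2.6),
$$\tfrac\delta4\|\theta\tilde u\|^2\le\mathfrak b(\theta\tilde u)=\|\tilde u\nabla\theta\|^2\le\tfrac\delta8\|\theta\tilde u\|^2+C\|\tilde u\|^2.$$
Therefore $\int_{\{\mathsf d\ge R/2\}}\tilde u^2\le Ce^{-aR}\|\tilde u\|^2$.

Take a $1$-Lipschitz cutoff $\chi$ equal to $1$ on $\{\mathsf d\le R/2\}$ and to $0$ on $\{\mathsf d\ge R/2+1\}$. Since $(1-\chi^2)\tilde u\in\mathcal D(\Omega)$,
$$\mathfrak b(\chi\tilde u)=\mathfrak b(\tilde u)+\|\tilde u\nabla\chi\|^2\le e^{-cR}\|\chi\tilde u\|^2.$$
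The functions $\chi\tilde u$ form a space of dimension $n_\Lambda(\lambda)$, supported in the balls $B(z,R)$. The min–max principle gives the second inequality. ∎

### 5.2 Proof of Theorem 2

Take $E=a_L$ and $\ell=L\sqrt E$. Then $|\Lambda|I(0)\to1$ and $b_L=E\beta^2/\|Q\|^2$.

**The Poisson limit.** To each well $z\in\Lambda$ attach the point $\big(\|Q\|^2(\mu_z+1)/\beta^2,\ z/\ell\big)$. Let $\mathsf B$ be a finite union of rectangles, bounded above in the first coordinate. By stationarity and Proposition 4.3, the mean number of points in $\mathsf B$ tends to $\int_{\mathsf B}e^x\,dx\,du$.

Let $\mathcal N_x$ count the points in $\mathsf B$ whose well lies in the unit cell at $x\in\mathbb Z^d$. These variables have three properties.

- They are uniformly bounded, and $\mathbb E\mathcal N_x\le C/|\Lambda|$.
- $\mathcal N_x$ is independent of $\{\mathcal N_y:|y-x|>7R\}$.
- By Lemma 3.1(i) and (3.1), the probability that $B(x,8R)$ contains two wells is at most $e^{-c/\beta^2}/|\Lambda|$.

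By the first and third properties, we may replace $\mathcal N_x$ by $1_{\{\mathcal N_x\ge1\}}$. The Chen–Stein bound [AGG, Theorem 1] then shows that $\sum_x\mathcal N_x$ is within $CR^d(|\Lambda|^{-1}+e^{-c/\beta^2})$, in total variation, of the Poisson law with the same mean. So the point process converges to the stated Poisson process. Since $\mathsf B$ may be unbounded below, the ordered points converge too.

Order the wells as $z_1,z_2,\dots$ by increasing levels $\mu_1,\mu_2,\dots$. By Lemma 5.1, for each fixed $k$ we have $0\le\mu_k-\lambda_k\le e^{-cR}$ with probability tending to one. Moreover, the gaps $\lambda_{k+1}-\lambda_k$ are of order $\beta^2$ in probability.

**Convergence in $L^2$.** Let $\phi_i$ be the normalized ground state of $B(z_i,R)$. Let $P_j$ and $P'_j$ be the projections onto the spans of $\varphi_1,\dots,\varphi_j$ and of $\phi_1,\dots,\phi_j$. Expanding in the eigenbasis of $\Lambda$ gives
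$$\sum_{i\le j}(\mu_i-\lambda_i)\ge(\lambda_{j+1}-\lambda_j)\operatorname{Tr}\big(P'_j(1-P_j)\big)=\tfrac12(\lambda_{j+1}-\lambda_j)\|P_j-P'_j\|_{HS}^2.$$
Taking $j=k-1$ and $j=k$ shows that $\min_\pm\|\varphi_k\pm\phi_k\|\to0$ in probability.

For every fixed $\delta'>0$, with probability tending to one, the noise is $\delta'$-tame at all lattice points near $\Lambda$. So Lemma 3.1(ii) applies to $\phi_k$ with arbitrarily small $\eta$. By Lemma 3.1(i), the well it provides is $z_k$. For a suitable sign of $\varphi_k$ we obtain, in probability,
$$\|\varphi_k-\psi_{z_k}\|\to0,\qquad\|\omega+Q_{z_k}^2\|_{H^{-2}(B(z_k,R))}\to0.\tag{5.2}$$

**Uniform convergence.** Work on $\mathcal G$, and use the decomposition (2.9) at a lattice point $x$. In $B(x,2)\cap\Lambda$, the function $v=e^{-w}\varphi_k$ is a weak solution of
$$-\operatorname{div}(e^{2w}\nabla v+Fv)+F\cdot\nabla v+\big(f+e^{2w}(h-\lambda_k)\big)v=0,$$
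and it vanishes on $\partial\Lambda$. The coefficients $w$ and $F$ are bounded. The zeroth-order coefficient is bounded in $L^2$, and $2>d/2$. The De Giorgi–Nash estimates [LU, Ch. 3, §§13–14] bound a Hölder norm of $v$ on $B(x,1)$, uniformly in $x$ and $E$.

Together with (5.2) and $\|w\|_\infty\le\beta^{1/2}$, this gives $\|\varphi_k-\psi_{z_k}\|_\infty\to0$. Since $\psi$ is strictly radially decreasing, every maximum point of $|\varphi_k|$ is at distance $o(1)$ from $z_k$. Undoing the scaling proves (a) and (b). ∎

### 5.3 Proof of Theorem 1

We first show that, for each fixed $s$,
$$\mathbb E\,n_\Lambda(-1+s\beta^2)\to e^{s\|Q\|^2}.\tag{5.3}$$
By Lemma 5.1, Proposition 4.3, (5.1) and the Cauchy–Schwarz inequality, it suffices to bound the second moments of $\mathcal N(-1+s\beta^2)$ and $n_\Lambda(-1+s\beta^2)$ by $e^{o(1)/\beta^2}$.

The first of these is a sum of bounded variables with dependence range $7R$ and bounded total mean. Its second moment is $O(R^d)$.

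By (2.7), the second is at most $\sum_xn_x$, where $n_x=n_{B(x,10R)}(-1+C/R^2)$ and $x$ runs over the lattice points near $\Lambda$. Under (2.9), we have $n_x=0$ if $\|h\|^2\le m-o(1)$, by (2.10) and (Q2). In all cases $n_x\le C(1+\|h\|^2)$, by (2.11). Hence $\mathbb En_x\le\mathbb En_x^2\le e^{-(m/2-o(1))/\beta^2}$. The $n_x$ have dependence range $O(R)$, so (5.3) follows.

Now tile $\mathbb R^d$ by translates of $\Lambda$. Let $\Lambda'$ be the cube of side $\ell+\beta^{-2}$. The corresponding translates of $\Lambda'$ carry a partition of unity as in (2.7), with $\theta=O(\beta^4)$. Superadditivity, (2.7) and the law of large numbers give
$$\mathbb E\,n_\Lambda(-1)\le|\Lambda|\,E^{-d/2}N(-E)\le\mathbb E\,n_{\Lambda'}(-1+C\beta^4).$$
If $-E$ is not a continuity point of $N$, apply the argument at continuity points slightly to its right.

By (5.3), applied to $\Lambda$ and to $\Lambda'$, both bounds tend to $1$. Thus $N(-E)\sim E^{d/2}I(0)\sim N_0(E)$. ∎

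## 6. Proof of Theorem 3

We return to the original units. We follow the multiscale scheme of von Dreifus and Klein [vDK], with a radial descent in the spirit of Chulaevsky's work. Dynamical localization is deduced as in [GK]. The inputs of the scheme must be proved without any pointwise bound on the potential.

In this section $|\cdot|$ is the sup norm, and $\|u\|_x=\|1_xu\|$. For an integer $r$, let $\square_r(x)=\{y:|y-x|<r+\frac12\}$.

### 6.1 Five inputs

**(A) Crude bounds.** Apply (2.7), (2.9) and (2.11) with one fixed large $E$. For every open subset $U$ of a cube of side $L\ge1$, we get
$$\mathbb P(\lambda_1(U)\le-t)\le CL^de^{-c\sqrt t},\qquad\big(\mathbb E\,n_U(\lambda)^2\big)^{1/2}\le C_\lambda L^d.$$

**(B) Wegner estimate.** Adding $a1_U$ to $\xi$ adds $a$ to $H_U$. The Cameron–Martin formula therefore gives
$$\mathbb E\,n_U(\lambda-a)=\mathbb E\big[n_U(\lambda)\,e^{a\langle\xi,1_U\rangle-a^2|U|/2}\big].$$
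Differentiate at $a=0$ and use (A). The derivative of $\lambda\mapsto\mathbb E\,n_U(\lambda)$ is at most $CL^{3d/2}$ on $(-\infty,3]$. Hence
$$\mathbb P\big(\operatorname{dist}(\lambda,\operatorname{spec}H_U)\le\eta\big)\le CL^{3d/2}\eta\qquad(\lambda\le1,\ \eta\le1).$$

**(C) Commutator bound.** Let $\Gamma\ge1-\lambda_1(U)$, and put $\|u\|_\Gamma^2=\mathfrak a(u)+\Gamma\|u\|^2$. For $u=e^wv$ and $\phi=e^w\tilde v$ in $\mathcal D(U)$, define
$$\mathfrak c_\chi(u,\phi)=\mathfrak a(\chi u,\phi)-\mathfrak a(u,\chi\phi)=\int e^{2w}\nabla\chi\cdot(v\nabla\tilde v-\tilde v\nabla v).$$
The Hermitian extension of $\mathfrak a$ satisfies
$$\lambda_1(U)\|u+i\phi\|^2\le\mathfrak a\big(e^{it\chi}(u+i\phi)\big)=\mathfrak a(u)+\mathfrak a(\phi)+2t\,\mathfrak c_\chi(u,\phi)+t^2\|(u+i\phi)\nabla\chi\|^2.$$
Take $t=\pm1/\|\nabla\chi\|_\infty$ and use homogeneity. This gives
$$|\mathfrak c_\chi(u,\phi)|\le\|\nabla\chi\|_\infty\|u\|_\Gamma\|\phi\|_\Gamma.\tag{6.1}$$
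The bound also holds for smooth potentials and, up to a factor $2$, for complex functions.

**(D) Local trace bound.** Let $(\lambda_n,\varphi_n)$ be the eigenpairs of $H_{\Lambda_L}$. Then, uniformly in $x$ and $L$,
$$\mathbb E\sum_{\lambda_n\le0}\|\varphi_n\|_x^2\le C.\tag{6.2}$$
To prove this, let $\chi=e^{-|\cdot-x|}$. Take a periodic partition $\sum_y\theta_y^2=1$ with $\theta_y$ supported in $\square_1(y)$, and write $H_y=H_{\square_1(y)\cap\Lambda_L}$. If $\lambda_n\le0$, two applications of (2.6) give $\sum_y\mathfrak a(\theta_y\chi\varphi_n)\le C_1\|\chi\varphi_n\|^2$. Therefore
$$\|\chi\varphi_n\|^2\le\sum_y\big\langle\theta_y\chi\varphi_n,\ (C_1+1-H_y)_+\,\theta_y\chi\varphi_n\big\rangle.$$
The sum over $n$ is at most $\sum_y\|\theta_y\chi\|_\infty^2\operatorname{Tr}(C_1+1-H_y)_+$. By (A), this has bounded expectation.

**(E) Passage to $\mathbb R^d$.** Almost surely, $H_{\Lambda_L}\to H$ in strong resolvent sense as $L\to\infty$ along the integers.

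Let $H^\varepsilon$ be the regularized operators of [HL2], which converge to $H$ in strong resolvent sense, in probability. Their Dirichlet restrictions converge to $H_{\Lambda_L}$ in norm resolvent sense, with their eigenvalues [Lab, MvZ].

Let $f$ be supported in $\Lambda_{L/4}$. Take cutoffs $\chi,\chi_1$ supported in $\Lambda_L$, with gradients $O(1/L)$, such that $\chi=1$ on $\Lambda_{L/4}$ and $\chi_1=1$ on $\operatorname{supp}\chi$. For $g\in L^2$, put $u=(H^\varepsilon_{\Lambda_L}-i)^{-1}f$ and $\phi=(H^\varepsilon-i)^{-1}g$. Then
$$\int g\,\big(\chi u-(H^\varepsilon-i)^{-1}f\big)=\mathfrak c_\chi(u,\chi_1\phi).$$
Apply (6.1) and (2.6), and let $\varepsilon\to0$. We obtain
$$\|\chi(H_{\Lambda_L}-i)^{-1}f-(H-i)^{-1}f\|\le CL^{-1}\big(1+|\lambda_1(\Lambda_L)|\big)\|f\|.$$
By (A) and the Borel–Cantelli lemma, the right side tends to zero. Every resolvent $\mathsf R$ at $i$ satisfies $\|\mathsf Rf\|^2=\operatorname{Im}\langle f,\mathsf Rf\rangle$, so the norms converge and the factor $\chi$ can be dropped. This proves (E).

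### 6.2 The induction

A *$\lambda$-solution in $\square_r(x)$* is a function $u\in\mathcal D(\square_{r+1}(x))$ such that $\mathfrak a(u,\phi)=\lambda\langle u,\phi\rangle$ for all $\phi\in\mathcal D(\square_r(x))$. After multiplication by a cutoff, solutions and eigenfunctions in larger cubes are such solutions.

The same holds for an eigenfunction $u$ of $H$. Indeed, by (E), the functions $u_L=(\lambda-i)(H_{\Lambda_L}-i)^{-1}u$ satisfy $u_L\to u$ and $H_{\Lambda_L}u_L\to\lambda u$. By (2.6), $\chi u_L$ is bounded in form norm for each fixed cutoff $\chi$, so the equation passes to the weak limit.

Fix a large integer $L_0$, and set
$$L_{k+1}=\lceil L_k^{3/2}\rceil,\qquad\rho_0=1,\qquad\rho_{k+1}=\rho_k(1-40L_k/L_{k+1}).$$
Then $\rho_k\ge\frac12$ for all $k$. Call $x\in\mathbb Z^d$ *$(k,\lambda)$-good* if every $\lambda$-solution in $\square_{L_k}(x)$ satisfies
$$\|u\|_x\le e^{-\rho_kL_k}\max_{|y-x|\le L_k}\|u\|_y.$$
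Otherwise call $x$ *bad*. This property depends only on the noise in $\square_{L_k+2}(x)$. Put
$$\pi_k=\sup_{|x-y|\ge3L_k}\mathbb P\big(\exists\lambda\le-E_0:\ x\text{ and }y\text{ are both }(k,\lambda)\text{-bad}\big).$$
These events are analytic sets, so they are measurable for the completed $\sigma$-fields.

**Lemma 6.1.** Write $\ell=L_k$ and $L=L_{k+1}$, and let $\lambda\le0$. Suppose that:

(a) $\square_L(x)$ does not contain four $(k,\lambda)$-bad points at mutual distances at least $3\ell$;

(b) $\lambda_1(\square_L(x))\ge-L$;

(c) $\operatorname{dist}(\lambda,\operatorname{spec}H_{\square_r(x)})\ge e^{-\sqrt L}$ for all $1\le r\le L$.

Then $x$ is $(k+1,\lambda)$-good.

*Proof.* Let $u$ be a solution in $\square_L(x)$, and let $\rho=\rho_k$. Put
$$M(r)=\max_{|y-x|=r}\|u\|_y,\qquad M^*(r)=\max_{r'\le r}M(r').$$
Suppose that no bad point has its distance to $x$ in the integer interval $[a,b]\subset[0,L]$. We claim that
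$$M^*(a)\le e^{-\rho(b-a-5\ell)}M^*(b).\tag{6.3}$$

We may assume $b-a>5\ell$. Start at a radius $r\in[a,b-\ell]$, and apply goodness repeatedly until the radius leaves that interval. This gives
$$M(r)\le\max\big\{e^{-\rho(r-a)}M^*(a),\ e^{-\rho(b-\ell-r)}M^*(b)\big\}.\tag{6.4}$$

Let $U=\square_{a+2\ell}(x)$. Take a cutoff $\chi$ equal to $1$ on $\square_{a+\ell+1}(x)$ and to $0$ outside $\square_{a+\ell+2}(x)$. Take $\chi_1=1$ on $\operatorname{supp}\nabla\chi$, supported within distance $1$ of that set. Put $\phi=(H_U-\lambda)^{-1}\chi u$. Since $u$ is a solution,
$$\|\chi u\|^2=(\mathfrak a-\lambda)(\chi u,\phi)=\mathfrak c_\chi(\chi_1u,\phi).$$
Take $\Gamma=L+1$. By (2.6), $\|\chi_1u\|_\Gamma\le C\sqrt L\,\|u\|_{L^2(\operatorname{supp}\chi_1)}$. By (c), $\|\phi\|_\Gamma\le C\sqrt L\,e^{\sqrt L}\|\chi u\|$. So (6.1) gives
$$M^*(a)\le L^3e^{\sqrt L}\max_{a+\ell\le r\le a+2\ell}M(r).$$
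For large $L_0$ we have $L^3e^{\sqrt L}\le\frac12e^{\rho\ell}$. Inserting (6.4) proves (6.3).

By (a), the radii of the bad points lie in at most three intervals of length $6\ell$. The other radii form at most four intervals, of total length at least $L-20\ell$. Applying (6.3) to each of them gives $M^*(0)\le e^{-\rho(L-40\ell)}M^*(L)$. ∎

Now let $|x-y|\ge3L$. We bound the probability that the hypotheses fail.

- By independence, (a) fails at $x$ for some $\lambda\le-E_0$ with probability at most $(3L)^{4d}\pi_k^2$.
- By (A), (b) fails with probability at most $CL^de^{-c\sqrt L}$.
- If (c) fails at both $x$ and $y$ for the same $\lambda\le0$, then two independent operators have eigenvalues below $1$ within $2e^{-\sqrt L}$ of each other. By (A) and (B), this has probability at most $L^Ce^{-\sqrt L}$.

Therefore
$$\pi_{k+1}\le2(3L_{k+1})^{4d}\pi_k^2+e^{-L_{k+1}^{1/3}}.$$
If $L_0$ is large, independently of $E_0\ge0$, this inequality propagates the bound
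$$\pi_k\le L_k^{-100-k}.\tag{6.5}$$

It remains to start the induction. Let $\chi$ equal $1$ on the cell at $x$ and be supported in $\square_1(x)$. For a solution $u$, (2.6) gives
$$\big(\lambda_1(\square_1(x))-\lambda\big)\|\chi u\|^2\le\|u\nabla\chi\|^2.$$
Hence $x$ is $(0,\lambda)$-good for all $\lambda\le-E_0$ whenever $\lambda_1(\square_1(x))\ge-E_0+Ce^{2L_0}$. Choose $E_0$ so large that this fails with probability at most $L_0^{-100}$. Then (6.5) holds for all $k$.

### 6.3 Conclusion

**Dynamical localization.** Let $3L_k\le|x-y|<3L_{k+1}$, and let $(\lambda_n,\varphi_n)$ be the eigenpairs of a much larger cube $\Lambda$. Outside an event of probability $\pi_k$, for each $\lambda_n\le-E_0$ one of $x,y$ is $(k,\lambda_n)$-good. In that case
$$\sum_{\lambda_n\le-E_0}\|\varphi_n\|_x\|\varphi_n\|_y\le e^{-L_k/2}\sum_{z\in\square_{L_k}(x)\cup\square_{L_k}(y)}\ \sum_{\lambda_n\le0}\|\varphi_n\|_z^2.$$
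Take the supremum over continuous $g$ with $|g|\le1$ and compact support in $(-\infty,-E_0)$. By (6.2),
$$\mathbb E\sup_g\|1_xg(H_\Lambda)1_y\|\le\pi_k+CL_k^de^{-L_k/2}.$$
By (E) and Fatou's lemma, the same bound holds for $H$. It extends to Borel $g$ by strong approximation. By (6.5), it decays faster than every power of $|x-y|$.

**Pure point spectrum.** By (6.2), (E) and Fatou's lemma, each $1_yP$ is almost surely Hilbert–Schmidt. Also, almost surely, $\sum_y\sup_t\|1_ye^{-itH}P1_x\|<\infty$ for every $x$. So the orbit $\{e^{-itH}Pf\}_{t\in\mathbb R}$ is precompact for every compactly supported $f$. Vectors with precompact orbit belong to the pure point subspace. Hence that subspace contains the range of $P$.

**Exponential decay.** By (6.5) and the Borel–Cantelli lemma, the following holds almost surely, for every $x$ and all large $k$. If $x$ is $(k,\lambda)$-bad and $\lambda\le-E_0$, then every $y$ with $3L_k\le|y-x|\le2L_{k+2}$ is $(k,\lambda)$-good.

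Let $Hu=\lambda u$, with $\|u\|=1$ and $\lambda<-E_0$. Choose $x$ with $\|u\|_x>0$. Then $x$ is $(k,\lambda)$-bad for all large $k$. For $L_{k+1}\le|y-x|\le L_{k+2}$, we can therefore apply goodness $\lfloor|y-x|/L_k\rfloor-3$ times, starting from $y$. This gives
$$\|u\|_y\le e^{-(|y-x|-4L_k)/2}\le e^{-|y-x|/4}.\qquad∎$$
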